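# The Rechester–Rosenbluth law for strongly anisotropic diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider heat conduction in three dimensions with conductivity $1$ along a divergence-free field and $\varepsilon\ll1$ across it. In 1978 Rechester and Rosenbluth predicted that chaotic field lines produce an effective conductivity of order $1/\log(1/\varepsilon)$. We prove this law, with its exact constant, for every smooth field on a closed 3-manifold whose field lines have a diffusion coefficient. No uniform hyperbolicity, mixing rate or ergodicity is assumed, and the lower bound needs no dynamical hypothesis. We also determine the sharp relaxation rate of the time-dependent problem on every ergodic component of positive volume.

## 1. Introduction

### 1.1 The problem

Let $M$ be a closed connected Riemannian 3-manifold with volume $\mu$, normalized by $\mu(M)=1$. Let $b$ be a $C^\infty$ divergence-free vector field, possibly with zeros. Let $D$ be a bounded measurable field of nonnegative symmetric matrices with $D+b\otimes b\ge d_0>0$. Following Bostan [Bo], consider

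$$\partial_tu=\operatorname{div}(D\nabla u)+\varepsilon^{-1}\operatorname{div}(b\otimes b\,\nabla u),\qquad 0<\varepsilon<1. \tag{1}$$

Write $\phi_t$ for the flow of $b$, $U_tg=g\circ\phi_t$ and $X=b\cdot\nabla$. The norm $\|\cdot\|$ of a function or a form is that of $L^2(\mu)$. Put

$$\ell=\log(1/\varepsilon),\qquad \langle g\rangle_T=\frac1{2T}\int_{-T}^TU_tg\,dt,\qquad \langle g\rangle=\lim_{T\to\infty}\langle g\rangle_T .$$

With $|\xi|_D^2=D\xi\cdot\xi$, the energy associated with (1) is

$$\mathcal E_\varepsilon(u)=\int (Xu)^2+\varepsilon|du|_D^2\,d\mu\ \ge\ d_0\,\varepsilon\|du\|^2. \tag{2}$$

Fix a smooth closed 1-form $\omega$, the imposed temperature gradient, and put $f=\omega(b)$. The **effective conductivity** is

$$K_\varepsilon=\min_{u\in H^1(M)}\int (f+Xu)^2+\varepsilon|\omega+du|_D^2\,d\mu . \tag{3}$$

Let $u_\varepsilon$ be a minimizer. For a periodic field in $\mathbb R^3$, take $M=\mathbb T^3$ and $\omega=\xi\cdot dx$. Then $K_\varepsilon/\varepsilon$ is the homogenized diffusivity of (1) in the direction $\xi$.

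Problem (3) includes the standard plasma model $|\nabla_\parallel T|^2+\varepsilon|\nabla_\perp T|^2$ for a nonvanishing magnetic field $B$. For this, take $b=B/|B|^2$ and $d\mu=|B|^2dx$.

### 1.2 Previous work

Rechester and Rosenbluth [RR] argued heuristically as follows. Suppose that field lines have no drift, diffuse with coefficient $\sigma^2/2$, and separate at exponential rate $\lambda$. Then, up to a numerical factor,

$$K_\varepsilon\approx\frac{\lambda\sigma^2}{\log(1/\varepsilon)}. \tag{RR}$$

This mechanism is a standard ingredient in fusion physics and in models of conduction in galaxy clusters [CC].

The rigorous asymptotic results concern non-chaotic fields.

* Bostan [Bo] identifies the limit of (1) as an averaged diffusion and formally derives a correction of order $\varepsilon$. He assumes that the flow preserves a positive definite matrix field. On a closed manifold this forces all Lyapunov exponents to vanish almost everywhere.
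* Drivas, Ginsberg and Grayer [DGG] prove algebraic convergence rates for steady temperatures in integrable fields. They also treat perturbations of size $O(\sqrt\varepsilon)$.

For irregular fields, Helander, Hudson and Paul [HHP] give variational bounds. Paul, Hudson and Helander [PHH] conjecture that the volume where parallel conduction dominates converges to the non-integrable volume. Rigorous results for chaotic *advection*, such as [TZ, CIN], concern the different operator $X+\varepsilon\Delta$ and its discrete analogues.

I know of no earlier proof of (RR), even up to constants for Anosov flows.

### 1.3 Results

Let $\lambda(x)=\lim_{t\to\pm\infty}|t|^{-1}\log\|d\phi_t(x)\|$ be the top Lyapunov exponent. By Pesin's theorem, $\{\lambda>0\}$ is, modulo a null set, an at most countable union of ergodic components $\Lambda_j$ of positive volume. We call these the **chaotic components** and write $\lambda_j=\lambda|_{\Lambda_j}$. Put

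$$S_T=\int_0^TU_t(f-\langle f\rangle)\,dt,\qquad K_0=\|\langle f\rangle\|^2 .$$

Thus $S_T$ is the displacement of a field line with its drift removed. We say that **the field lines diffuse** if

$$\lim_{T\to\infty}\frac1T\int_AS_T^2\,d\mu\quad\text{exists and is finite for every Borel set }A\subset M. \tag{H}$$

By the Vitali–Hahn–Saks theorem, (H) implies that $\{S_T^2/T\}_{T>0}$ is uniformly integrable and that the limit is $\int_A\sigma^2d\mu$ for some $\sigma^2\in L^1$. The function $\sigma^2$ is flow-invariant, because $U_tS_T-S_T=O(|t|)$. So (H) says that the coefficient $\sigma^2$ in (RR) exists.

Without assuming (H), define $\underline\sigma_j^2\in[0,\infty]$ as follows. Consider all limits in law of $(S_{T_n}-c_n)/\sqrt{T_n}$ under $\mu(\cdot\,|\Lambda_j)$, where $T_n\to\infty$ and $c_n\in\mathbb R$. Let $\underline\sigma_j^2$ be the infimum of their variances, with $\inf\emptyset=\infty$. Under (H), uniform integrability gives $\underline\sigma_j^2=\sigma^2|_{\Lambda_j}$.

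**Theorem A (the Rechester–Rosenbluth law).**

1. *For every $b$,*
$$\liminf_{\varepsilon\to0}\ \ell\,(K_\varepsilon-K_0)\ \ge\ \sum_j\mu(\Lambda_j)\,\lambda_j\,\underline\sigma_j^2 .$$
2. *If (H) holds, then*
$$\boxed{\,K_\varepsilon=K_0+\frac{1}{\log(1/\varepsilon)}\Big(\int_M\lambda\,\sigma^2\,d\mu+o(1)\Big).\,}$$
3. *If (H) holds, then $\varepsilon\int|\omega+du_\varepsilon|_D^2\,d\mu=o(1/\ell)$, and on each chaotic component*
$$\big\|f+Xu_\varepsilon-\langle f\rangle_{\ell/(2\lambda_j)}\big\|_{L^2(\Lambda_j)}=o(\ell^{-1/2}).$$
*If moreover $\sigma>0$ on $\Lambda_j$, then*
$$\mu\big\{x\in\Lambda_j:\ (f+Xu_\varepsilon)^2>\varepsilon|\omega+du_\varepsilon|_D^2\big\}\longrightarrow\mu(\Lambda_j).$$

The coefficient of $1/\log(1/\varepsilon)$ does not depend on $D$. Part 1 shows that superdiffusion, in the sense that some $\underline\sigma_j=\infty$, makes the correction larger than any multiple of $1/\ell$. So Part 2 does need a hypothesis.

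Part 3 identifies the parallel heat flux. It is the average of $f$ over a field-line segment of duration $\ell/\lambda$. The last assertion is the Paul–Hudson–Helander prediction for the cell problem (3) on diffusive chaotic components.

The second theorem concerns (1) itself and does not use (H). Let $\Lambda$ be any ergodic component of positive volume, with exponent $\lambda\ge0$, and let $\mathbb P=\mu(\cdot\,|\Lambda)$. Let $u^\varepsilon$ solve (1) with datum $u_0$, and set

$$R_\varepsilon(\tau)=\sup_{|u_0|\le1}\big\|u^\varepsilon(\tau\varepsilon\ell^2)-\langle u_0\rangle\big\|_{L^2(\mathbb P)} .$$

**Theorem B (sharp relaxation rate).** *For every $\gamma>\pi^2\lambda^2$ there is $c_\gamma>0$ such that, for all $\tau>0$,*

$$c_\gamma e^{-\gamma\tau}\le\liminf_{\varepsilon\to0}R_\varepsilon(\tau)\le\limsup_{\varepsilon\to0}R_\varepsilon(\tau)\le e^{-\pi^2\lambda^2\tau}.$$

For an ergodic field, $\lambda$ equals the Kolmogorov–Sinai entropy $h_{KS}$, by Pesin's formula. Hence bounded temperatures relax uniformly on the time scale $\varepsilon\log^2(1/\varepsilon)$ if and only if $h_{KS}>0$. The rate on that scale is exactly $\pi^2h_{KS}^2$.

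**Theorem C (examples).**

1. *Every volume-preserving Anosov field satisfies (H). For such a field, $K_\varepsilon-K_0\sim h_{KS}\,\sigma^2/\log(1/\varepsilon)$ with $\sigma>0$, unless $f-\int f\,d\mu$ integrates to zero over every closed orbit.*
2. *There is a $C^\infty$ periodic divergence-free field in $\mathbb R^3$ with the following property. For every $\xi=(\xi_1,\xi_2,0)\ne0$, one has $K_\varepsilon\sim c(\xi)/\log(1/\varepsilon)$ with $c(\xi)>0$.*

We do not treat domains with boundary or random fields. Nor do we verify (H) for particular fields with mixed dynamics, such as ABC flows.

**Idea of the proof.** By (2), a function of moderate energy is nearly constant at scale $\sqrt\varepsilon=e^{-\ell/2}$. Its value at $x$ can therefore depend on the field line through $x$ only for times $|t|\le\ell/(2\lambda)$. Section 2 turns this into an asymptotic independence statement. Extremal inequalities for finitely dependent stationary sequences then give the sharp constants.

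## 2. Asymptotic independence

Fix a chaotic component $\Lambda$ with exponent $\lambda>0$. Write $\mathbb P=\mu(\cdot\,|\Lambda)$, and $\mathbb E$ for the corresponding expectation.

### 2.1 Input from Pesin theory

Almost everywhere on $\{b=0\}$ we have $\nabla b=0$, so all exponents vanish there. Almost everywhere else, recurrence gives exponent zero in the direction of $b$. Since volume is preserved, the exponents on $\Lambda$ are $\lambda,0,-\lambda$. Define

$$W^s(x)=\Big\{y:\limsup_{t\to\infty}t^{-1}\log\operatorname{dist}(\phi_tx,\phi_ty)\le-\lambda\Big\},\qquad W^{cs}(x)=\bigcup_{t\in\mathbb R}\phi_tW^s(x).$$

Define $W^u(x)$ like $W^s(x)$, with time reversed. We use two standard results [P, PS, BP].

* **Stable manifold theorem.** Almost all of $\Lambda$ is covered by countably many compact sets, called blocks. For $x$ in a block there are smooth curves $\gamma^s(x)\subset W^s(x)$ and $\gamma^u(x)\subset W^u(x)$ centered at $x$. They have uniform size and depend continuously on $x$ in the $C^1$ topology. Their tangents at $x$ form a basis together with $b(x)$. Curves of the same type that meet are arcs of one injectively immersed curve.
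* **Absolute continuity.** Within a block, holonomy along the curves $\gamma^u$ between smooth transversal surfaces preserves null sets in both directions. So does holonomy along the surfaces swept out by the $\gamma^s$ under the flow, between smooth transversal curves.

**Lemma 1.** *Modulo a null set, $\Lambda$ is a countable disjoint union of Borel sets $E$ with the following property. There are Borel maps $\pi^s,\pi^u:E\to M$ with $\pi^sx\in W^{cs}(x)$ and $\pi^ux\in W^u(x)$, and the image of $\mu|_E$ under $(\pi^s,\pi^u)$ is absolutely continuous with respect to the product of its marginals.*

*Proof.* Near a point $p$ of a block, take flow-box coordinates centered at $p$ in which $b=\partial_3$ and $\gamma^u(p),\gamma^s(p)$ are tangent to $\partial_1,\partial_2$. Let $E$ be a small compact neighborhood of $p$ in the block. For $x\in E$, the curves $\gamma^u(x)$ and $\gamma^s(x)$ are locally graphs over $x_1$ and $x_2$ respectively.

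Let $\pi^ux$ be the point of $\gamma^u(x)$ in the plane $\{x_1=0\}$. To define $\pi^sx$, take the point of $\gamma^s(x)$ with $x_2=0$ and flow it to the $x_1$-axis.

Let $Z$ be a Borel null subset of (axis)$\times$(plane), and let $E'=(\pi^s,\pi^u)^{-1}Z$. The map $\Theta x=(x_1,\pi^ux)$ is continuous and injective on $E$, so $\Theta E'$ is Borel. For almost every $z$ in the plane, the section of $Z$ at $z$ has zero length. The points of $E'$ with $\pi^ux=z$ lie on one unstable curve, and by absolute continuity they form a set of zero length in it. By Fubini's theorem, $\Theta E'$ is null.

Hence $\pi^u(E'\cap\{x_1=c\})$ has zero area for almost every $c$. By absolute continuity, so does $E'\cap\{x_1=c\}$. Thus $\mu(E')=0$.

The joint law is therefore absolutely continuous with respect to a product measure, and hence with respect to the product of its own marginals. The same holds for Borel subsets of $E$. So we may take a countable cover by such sets, make it disjoint, and intersect with $\Lambda$. ∎

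### 2.2 Past and future sequences

Let $(G_n)$ be a uniformly bounded sequence of complex Borel functions on $M$. Call it a **future sequence** if, after a uniformly bounded modification that tends to $0$ in $L^2(\mathbb P)$,

$$G_n(y)-G_n(x)\to0\quad\text{for a.e. }x\in\Lambda\text{ and every }y\in W^{cs}(x). \tag{4}$$

Define **past sequences** in the same way, with $W^u(x)$ in place of $W^{cs}(x)$. Each class contains the constants and is closed under sums and products.

The next lemma is a version of Hopf's argument for sequences. Related uses of that argument appear in [CHT, AF].

**Lemma 2.** *If $(G_n)$ is a future sequence and $(H_n)$ is a past sequence, then $\mathbb E[G_nH_n]-\mathbb EG_n\,\mathbb EH_n\to0$.*

*Proof.* We may assume (4), its analogue for $H_n$, and $\mathbb EG_n=0$. By (4), every weak limit point of $G_n$ in $L^2(\mathbb P)$ is flow-invariant. By ergodicity, $G_n\rightharpoonup0$.

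It suffices to show that $\int_EG_nH_n\,d\mu\to0$ for each set $E$ of Lemma 1. Write the joint law there as $\rho\,\nu^s\otimes\nu^u$, where $\nu^s,\nu^u$ are its marginals. By dominated convergence,

$$\int_EG_nH_n\,d\mu=\iint G_n(y)H_n(z)\rho(y,z)\,\nu^s(dy)\,\nu^u(dz)+o(1). \tag{5}$$

For bounded Borel $\alpha$ we likewise have

$$\int G_n\alpha\,d\nu^s=\int_EG_n\cdot(\alpha\circ\pi^s)\,d\mu+o(1)\to0 .$$

Since the $G_n$ are uniformly bounded, this extends to all $\alpha\in L^1(\nu^s)$. Apply it with $\alpha=\rho(\cdot,z)$, and use dominated convergence in $z$ in (5). ∎

**Lemma 3.** *Let $\ell_n\to\infty$.*

(a) *For $\theta\in\mathbb R$, the sequence $\exp(i\theta S_{t_n}/\sqrt{\ell_n})$ is a future sequence if all $t_n\ge0$, and a past sequence if all $t_n\le0$.*

(b) *Let $F_n\in H^1(M)$ be uniformly bounded, with $\|XF_n\|\to0$ and $\|dF_n\|\le Ce^{\beta\ell_n}$ for some $\beta>0$. If $r>\beta/\lambda$, then $U_{r\ell_n}F_n$ is a future sequence and $U_{-r\ell_n}F_n$ is a past sequence.*

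*Proof.* We prove the future statements. The past statements follow by reversing time.

(a) In $S_t$, replace $\langle f\rangle$ by the constant $\mathbb Ef$. This changes nothing almost everywhere on $\Lambda$. Since $f$ is Lipschitz, $\sup_{t\ge0}|S_t(y)-S_t(x)|<\infty$ for $y\in W^{cs}(x)$. This gives (4).

(b) Choose $\beta'\in(\beta,r\lambda)$ and mollify $F_n$ at scale $e^{-\beta'\ell_n}$. The resulting functions $\widehat F_n$ are uniformly bounded and satisfy

$$\|\widehat F_n-F_n\|\to0,\qquad \operatorname{Lip}\widehat F_n\le Ce^{\beta'\ell_n}.$$

Choose $m_n\to\infty$ with $m_n\|XF_n\|\to0$, and put

$$G_n=\frac1{m_n}\int_0^{m_n}U_{r\ell_n+t}\widehat F_n\,dt .$$

Then $\|G_n-U_{r\ell_n}F_n\|\to0$, and $|U_tG_n-G_n|\le C|t|/m_n$ everywhere. For $y\in W^s(x)$,

$$|G_n(y)-G_n(x)|\le Ce^{(\beta'-r\lambda+o(1))\ell_n}\to0 .$$

Together these give (4). ∎

## 3. The lower bound: Theorem A(1)

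Put $q=f-\langle f\rangle+Xu_\varepsilon$. Since $\langle q\rangle=0$,

$$K_\varepsilon-K_0=\|q\|^2+\varepsilon\int|\omega+du_\varepsilon|_D^2\,d\mu . \tag{6}$$

By Fatou's lemma for sums, it suffices to prove on each chaotic component that

$$\liminf_{\varepsilon\to0}\ \ell\,\mathbb Eq^2\ \ge\ \lambda\,\underline\sigma^2 . \tag{7}$$

Take a sequence $\varepsilon_n\to0$ along which $\ell\,\mathbb Eq^2\to\kappa^2<\infty$. We pass to subsequences freely, and we omit the index $n$ on $\varepsilon$ and $\ell$. Define

$$V_n(s)=\ell^{-1/2}U_{s\ell}u_\varepsilon,\qquad W_n(s)=\ell^{-1/2}S_{s\ell},$$

$$Q_n(s)=\ell^{-1/2}\int_0^{s\ell}U_tq\,dt=W_n(s)+V_n(s)-V_n(0).$$

Testing (3) with $u=0$ gives $K_\varepsilon\le C$. Hence $\|Xu_\varepsilon\|\le C$ and $\|du_\varepsilon\|\le Ce^{\ell/2}$. So Lemma 3(b) applies to $e^{i\theta V_n(0)}$ with $\beta=1/2$.

Fix $r>1/(2\lambda)$. Say that a real sequence $Z_n$ *lies after $s$* if $U_{-s\ell}e^{i\theta Z_n}$ is a future sequence for every real $\theta$. Define *lies before $s$* using past sequences. Both properties are preserved by linear combinations. Lemmas 2 and 3 give three rules.

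* $V_n(s')$ lies after $s$ if $s'\ge s+r$, and before $s$ if $s'\le s-r$.
* $W_n(s'')-W_n(s')$ lies after $s$ if $s',s''\ge s$, and before $s$ if $s',s''\le s$.
* If $Z_n$ lies before $s$ and $Z_n'$ lies after $s$, then for all real $\theta,\theta'$,
$$\mathbb Ee^{i\theta Z_n+i\theta'Z_n'}=\mathbb Ee^{i\theta Z_n}\,\mathbb Ee^{i\theta'Z_n'}+o(1). \tag{8}$$

**Step 1: an upper bound on the limiting variance of $Q_n$.** Fix integers $m,N\ge1$. Put $h=2r/m$ and $s=N(m+1)h$, so that $s>2r$. The increments

$$Q_n((k+1)h)-Q_n(kh),\qquad 0\le k<N(m+1),$$

are centered, with second moments at most $h^2\ell\,\mathbb Eq^2$. Along a subsequence they converge jointly in law to centered variables $Y_k$ with $\mathbb EY_k^2\le\kappa^2h^2$.

If $k'\ge k+m+1$, then the $k$-th increment lies before $(k+1)h+r$ and the $k'$-th lies after it. By (8), $Y_k$ and $Y_{k'}$ are independent.

Let $Q=\sum_kY_k$, which is the limit in law of $Q_n(s)$. Split this sum into the $m+1$ residue classes modulo $m+1$. Each class consists of $N$ orthogonal terms. Therefore

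$$\mathbb EQ^2\le(m+1)^2N\kappa^2h^2=(2r+h)\,\kappa^2s. \tag{9}$$

This is an elementary form of the Boas–Kac inequality for positive definite functions of compact support [BK].

**Step 2: a lower bound on the same variance.** Write $Q_n(s)=A_n+B_n+C_n$, where

$$A_n=W_n(r)-V_n(0),\qquad B_n=W_n(s-r)-W_n(r),$$

$$C_n=W_n(s)-W_n(s-r)+V_n(s).$$

Here $A_n$ lies before $r$, and $B_n+C_n$ lies after $r$. Also $B_n$ lies before $s-r$, and $C_n$ lies after $s-r$. Applying (8) twice gives

$$\mathbb Ee^{i\theta Q_n(s)}=\mathbb Ee^{i\theta A_n}\,\mathbb Ee^{i\theta B_n}\,\mathbb Ee^{i\theta C_n}+o(1).$$

Consequently

$$\liminf_n|\mathbb Ee^{i\theta B_n}|^2\ge|\mathbb Ee^{i\theta Q}|^2\ge1-\theta^2\,\mathbb EQ^2 . \tag{10}$$

The function $|\mathbb Ee^{i\theta B_n}|^2$ is the characteristic function of the difference of two independent copies of $B_n$. By (10) and the usual truncation inequality, these differences are tight. Hence $B_n-\operatorname{median}(B_n)$ is tight.

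Let $B$ be a limit in law of this centered sequence, and let $B'$ be an independent copy. By Fatou's lemma and (10),

$$\mathbb E(B-B')^2\le\liminf_{\theta\to0}2\theta^{-2}\big(1-|\mathbb Ee^{i\theta B}|^2\big)\le2\,\mathbb EQ^2 .$$

Thus $\operatorname{Var}B\le\mathbb EQ^2$. Now $B_n$ has the law of $\ell^{-1/2}S_{(s-2r)\ell}$. The definition of $\underline\sigma$ and (9) therefore give

$$(s-2r)\,\underline\sigma^2\le\operatorname{Var}B\le(2r+h)\,\kappa^2s .$$

Let $N\to\infty$, then $m\to\infty$, then $r\downarrow1/(2\lambda)$. This proves (7). ∎

## 4. The upper bound and the heat flux

Fix $C_0>0$ with $\|d\phi_t(x)\|\le e^{C_0|t|}$ for all $t$ and $x$. We need cutoffs that remove orbits of atypically fast expansion and vary very slowly along the flow.

**Lemma 4.** *Let $A$ be an invariant set of positive measure. Let $r,\beta>0$ satisfy $r\operatorname{ess\,sup}_A\lambda<\beta$. For large $\ell$ there are Lipschitz functions $\chi_\ell:M\to[0,1]$ such that:*

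(a) *$\chi_\ell-1_A$ and $\ell X\chi_\ell$ are uniformly bounded and tend to $0$ in measure;*

(b) *$|d\chi_\ell|\le e^{\beta\ell}$ almost everywhere, and $\|d\phi_t(x)\|\le e^{\beta\ell}$ whenever $\chi_\ell(x)>0$ and $|t|\le r\ell$.*

*Proof.* Put $N=\sqrt\ell$. Choose $g_\ell:M\to[0,1]$ with $\operatorname{Lip}g_\ell\le\ell$ and $g_\ell\to1_A$ in $L^1$. Set

$$a_\ell=\frac1N\log\max\big(\|d\phi_N\|,\|d\phi_{-N}\|\big)+\frac\beta r(1-g_\ell),$$

where the norms are pointwise operator norms. These functions are nonnegative and uniformly bounded. By Gronwall's inequality, $\operatorname{Lip}a_\ell\le e^{O(N)}$. They converge in $L^1$ to the invariant function $\lambda+(\beta/r)1_{M\setminus A}$.

For $t\ge0$, split $[0,t]$ at the points of $s+N\mathbb Z$, apply the chain rule, and average over $s\in[0,N]$. This gives

$$\log\|d\phi_{\pm t}(x)\|\le2C_0N+\int_0^ta_\ell(\phi_{\pm s}x)\,ds. \tag{11}$$

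Let $I^\pm=\int_0^rU_{\pm s\ell}a_\ell\,ds$. Since the limit of $a_\ell$ is invariant,

$$I^\pm\to r\lambda+\beta1_{M\setminus A},\qquad \ell XI^\pm=\pm(U_{\pm r\ell}a_\ell-a_\ell)\to0 .$$

Both limits hold in $L^1$, and both sequences are uniformly bounded.

Choose $\beta'$ with $r\operatorname{ess\,sup}_A\lambda<\beta'<\beta$. Choose a smooth $\vartheta:\mathbb R\to[0,1]$ that equals $1$ up to $r\operatorname{ess\,sup}_A\lambda$ and vanishes on $[\beta',\infty)$. Then $\chi_\ell=\vartheta(I^+)\vartheta(I^-)$ satisfies (a).

On the open set $\{\chi_\ell>0\}$, (11) gives $\|d\phi_t\|\le e^{\beta'\ell+O(N)}$ for $|t|\le r\ell$. A bound of the same form follows for $|dI^\pm|$ on that set. Since $d\chi_\ell=0$ almost everywhere outside it, (b) holds. ∎

### Proof of Theorem A(2)

Assume (H). Define the smooth function

$$v_T=\frac1{2T}\int_{-T}^T\int_0^tU_sf\,ds\,dt=\frac1{2T}\int_{-T}^TS_t\,dt .$$

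Then $f+Xv_T=\langle f\rangle_T$. Put

$$g_T=\langle f\rangle_T-\langle f\rangle=\frac{U_{-T}S_{2T}}{2T}.$$

By (H) and Jensen's inequality, the families $\{Tg_T^2\}$ and $\{v_T^2/T\}$ are uniformly integrable.

Fix $\eta>0$. Consider the finitely many sets $A_k=\{k\eta\le\lambda<(k+1)\eta\}$, $k\ge0$, of positive measure, and put $r_k=1/(2(k+2)\eta)$. Choose $\beta<1/2$ with $r_k(k+1)\eta<\beta$ for all these $k$. Let $\chi_k$ be the cutoff of Lemma 4 for $(A_k,r_k,\beta)$, and let $r_*=\beta/C_0$.

Write $v_k,g_k$ for $v_T,g_T$ at $T=r_k\ell$, and $v_*,g_*$ for the same functions at $T=r_*\ell$. Our trial function is

$$w=v_*+\sum_k\chi_k(v_k-v_*).$$

The choice of $r_*$ and Lemma 4(b) give $|dw|\le C\ell e^{\beta\ell}$. Since $\beta<1/2$,

$$\varepsilon\int|\omega+dw|_D^2\,d\mu=o(1/\ell).$$

Moreover,

$$f-\langle f\rangle+Xw=\sum_k1_{A_k}g_k+\sum_k(\chi_k-1_{A_k})(g_k-g_*)+\sum_k(v_k-v_*)X\chi_k .$$

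By Lemma 4(a) and uniform integrability, the last two sums are $o(\ell^{-1/2})$ in $L^2$. By (H),

$$\ell\int_{A_k}g_k^2\,d\mu\to\frac1{2r_k}\int_{A_k}\sigma^2d\mu\le\int_{A_k}(\lambda+2\eta)\sigma^2d\mu .$$

Let $\mathcal J_\varepsilon$ denote the functional in (3). We have shown that

$$\limsup_{\varepsilon\to0}\ \ell\,\big(\mathcal J_\varepsilon(w)-K_0\big)\le\int(\lambda+2\eta)\sigma^2d\mu . \tag{12}$$

Let $\eta\to0$ and combine this with Part 1. ∎

### Proof of Theorem A(3)

The lower bound (7) involves only $q$. So (6) and Part 2 show that the perpendicular energy is $o(1/\ell)$.

Since $u_\varepsilon$ minimizes a quadratic functional, $\mathcal E_\varepsilon(w-u_\varepsilon)=\mathcal J_\varepsilon(w)-K_\varepsilon$. If $\Lambda_j\subset A_k$, then (12) and Part 2 give

$$\limsup_{\varepsilon\to0}\ \ell\,\|q-g_{r_k\ell}\|_{L^2(\Lambda_j)}^2\le2\eta\int\sigma^2d\mu .$$

As $\eta\to0$, we have $r_k\to1/(2\lambda_j)$. Because $\|S_t-S_{t'}\|\le C|t-t'|^{1/2}$, the maps $r\mapsto\sqrt\ell\,g_{r\ell}\in L^2$ are equicontinuous at each $r>0$. This proves the formula for the flux.

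For the last assertion we derive a central limit theorem on $\Lambda_j$ by the classical blocking argument. Fix $\theta\in\mathbb R$ and an integer $m$. Repeated use of Lemmas 2 and 3(a) gives

$$\mathbb Ee^{i\theta S_T/\sqrt T}=\big(\mathbb Ee^{i\theta S_{T/m}/\sqrt T}\big)^m+o(1)\qquad(T\to\infty).$$

By Taylor's formula and uniform integrability,

$$\limsup_{T\to\infty}\Big|\mathbb Ee^{i\theta S_{T/m}/\sqrt T}-1+\frac{\theta^2\sigma^2}{2m}\Big|=o(1/m)\qquad(m\to\infty).$$

Thus $S_T/\sqrt T$ converges in law to $\mathcal N(0,\sigma^2)$. By the flux formula, $\sqrt\ell\,q$ converges in law to $\mathcal N(0,\lambda_j\sigma^2)$.

If $\sigma>0$, this law has no atoms. Since $f+Xu_\varepsilon$ differs from $q$ by a constant on $\Lambda_j$,

$$\lim_{a\downarrow0}\ \limsup_{\varepsilon\to0}\ \mathbb P\{\ell(f+Xu_\varepsilon)^2\le a\}=0 .$$

On the other hand, $\ell\varepsilon|\omega+du_\varepsilon|_D^2\to0$ in probability. The assertion follows. ∎

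## 5. Relaxation: proof of Theorem B

Put $\mathcal Q=\ell^2\mathcal E_\varepsilon$ and $u(\tau)=u^\varepsilon(\tau\varepsilon\ell^2)$. Then $u$ is the heat flow of the Dirichlet form $\mathcal Q$. Expectations, variances and covariances refer to $\mathbb P$.

### 5.1 The upper bound

**Lemma 5.** *As $\varepsilon\to0$, uniformly over real $F\in H^1(M)$ with $|F|\le2$,*

$$\pi^2\lambda^2\mu(\Lambda)\operatorname{Var}F\le\mathcal Q(F)+o(1).$$

*Proof.* We may assume $\lambda>0$. It suffices to consider sequences $\varepsilon_n\to0$ and $F_n$ with $\mathcal Q(F_n)$ bounded and $\ell^2\,\mathbb E(XF_n)^2\to\kappa^2$. By (2), Lemma 3(b) applies with $\beta=1/2$.

Fix $r>1/(2\lambda)$ and an integer $m\ge2$, and put $h=2r/m$. Along a subsequence, the limits

$$c_k=\lim_n\operatorname{Cov}(F_n,U_{kh\ell}F_n)$$

exist and form a positive definite sequence. By Lemmas 2 and 3, $c_k=0$ for $|k|\ge m$. So $\sum_kc_ke^{ik\theta}$ is a nonnegative trigonometric polynomial of degree at most $m-1$. For such a polynomial, Fejér's inequality [F] states that $|c_1|\le c_0\cos\frac\pi{m+1}$.

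Also $2(c_0-c_1)=\lim\mathbb E(U_{h\ell}F_n-F_n)^2\le\kappa^2h^2$. Hence

$$\kappa^2\ge\frac{2m^2}{(2r)^2}\Big(1-\cos\frac\pi{m+1}\Big)c_0 .$$

Letting $m\to\infty$ and $r\downarrow1/(2\lambda)$ gives $\kappa^2\ge\pi^2\lambda^2c_0$. Finally, $\liminf\mathcal Q(F_n)\ge\mu(\Lambda)\kappa^2$. ∎

Subtract a constant from $u_0$ so that $\mathbb Eu_0=0$. Then $\mathbb Eu_0^2\le1$, and $|u|\le2$ by the maximum principle. The energy identity gives $\int_0^\infty\mathcal Q(u)\,d\tau\le2$.

Take $\chi$ from Lemma 4 with $A=\Lambda$, $\beta=1/4$ and $r$ small. Then $\chi\to1_\Lambda$ in $L^2$ and $\mathcal Q(\chi)\to0$. All errors below are uniform in $u_0$ and locally uniform in $\tau$.

By the Cauchy–Schwarz inequality,

$$\Big|\int\chi\,(u(\tau)-u_0)\,d\mu\Big|\le\big(2\tau\mathcal Q(\chi)\big)^{1/2}\to0 .$$

Thus $y(\tau)=\|\chi u(\tau)\|^2$ satisfies $y=\mu(\Lambda)\operatorname{Var}(\chi u)+o(1)$. By the product rule and Lemma 5,

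$$y'=-2\mathcal Q(u,\chi^2u)\le-2\mathcal Q(\chi u)+8\mathcal Q(\chi)\le-2\pi^2\lambda^2y+o(1).$$

Gronwall's inequality gives the upper bound in Theorem B.

### 5.2 The lower bound

We shall construct uniformly bounded functions $F=F_\varepsilon\in H^1$ such that

$$\liminf\|F\|>0,\qquad\limsup\frac{\mathcal Q(F)}{\|F\|^2}<\gamma,\qquad\mathbb EF\to0,\qquad\|F\|_{L^2(M\setminus\Lambda)}\to0 . \tag{13}$$

This suffices. Take $u_0$ to be a fixed multiple of $F$ with $|u_0|\le1$. The spectral theorem and Jensen's inequality give $\int u(\tau)u_0\,d\mu\ge e^{-\gamma\tau}\|u_0\|^2$ for small $\varepsilon$. With (13), this yields $\liminf R_\varepsilon(\tau)\ge c_\gamma e^{-\gamma\tau}$.

**A slowly varying function.** Fix $p\in(0,1)$ and $\eta>0$, and put $N=\eta\ell$. Choose a point in the support of $\mathbb P$ where $b\ne0$. Let $\Sigma_\varrho$ be small concentric discs of radius $\varrho$ about this point, transverse to $b$.

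The function $\varrho\mapsto\mathbb P(\phi_{[-N,N]}\Sigma_\varrho)$ vanishes at $0$ and is $CN$-Lipschitz. For each fixed $\varrho>0$ it tends to $1$ as $N\to\infty$, by ergodicity. So for large $N$ we can choose $\varrho$ at which it equals $p$.

Take $\zeta:M\to[0,1]$ equal to $1$ on $\Sigma_\varrho$, supported in $\phi_{[-N^{-2},N^{-2}]}\Sigma_{\varrho+N^{-2}}$, and with $\operatorname{Lip}\zeta\le CN^2$. Put

$$H=\sup_{t\in\mathbb R}\,(1-|t|/N)_+\,U_t\zeta .$$

Then $0\le H\le1$, $|XH|\le1/N$ and $\mathbb EH\le p+O(1/N)$. For large $\ell$, also $\operatorname{Lip}H\le e^{2C_0\eta\ell}$.

The set $\phi_{[-N/4,N/4]}\Sigma_\varrho$ has probability at least $p/4$, because four of its translates cover $\phi_{[-N,N]}\Sigma_\varrho$. On this set, $U_tH\ge1/2$ for $|t|\le N/4$. Therefore

$$\mathbb E[H\,U_tH]\ge p/16\qquad(|t|\le N/4). \tag{14}$$

**The case $\lambda=0$.** Take $p=1/32$, so that $\operatorname{Var}H\ge2^{-10}-o(1)$. Take $\chi$ from Lemma 4 with $A=\Lambda$, $r=\eta$ and $\beta=1/4$, and set $F=\chi\,(H-\mathbb EH)$. On $\{\chi>0\}$ we have $|dH|\le CN^2e^{\ell/4}$. Hence $\limsup\mathcal Q(F)\le\mu(\Lambda)\eta^{-2}$, and (13) holds when $\eta$ is large.

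**The case $\lambda>0$.** Since $\gamma>\pi^2\lambda^2$, we can choose $r<1/(2\lambda)$ and a real $\psi\in C_c^\infty(-r,r)$ with $\int\psi'^2<\gamma\int\psi^2$. Choose $\beta\in(r\lambda,1/2)$, and let $\chi$ be the cutoff for $(\Lambda,r,\beta)$.

Take $p=\lambda/(512C_0)$. Take $\eta$ small enough that $\beta+2C_0\eta<1/2$. Set

$$\Phi=\int\psi(s)\,U_{s\ell}(H-\mathbb EH)\,ds,\qquad F=\chi\Phi .$$

Then $|dF|\le Ce^{(\beta+2C_0\eta)\ell}$, so the perpendicular part of $\mathcal Q(F)$ tends to $0$. By Lemma 4(a), the last two conditions in (13) hold, and

$$\|F\|^2=\mu(\Lambda)\,\mathbb E\Phi^2+o(1),\qquad\mathcal Q(F)=\mu(\Lambda)\,\mathbb E(\ell X\Phi)^2+o(1).$$

The functions $s\mapsto\operatorname{Cov}(H,U_{s\ell}H)$ are uniformly Lipschitz. Let $c$ be any subsequential limit as $\ell\to\infty$. By Lemmas 2 and 3(b), $c$ vanishes outside $[-a,a]$, where $a=4C_0\eta/\lambda$.

Also $c\ge-p^2$ everywhere, and by (14), $c\ge p/16-p^2$ on $[-\eta/4,\eta/4]$. Our choice of $p$ gives $2ap^2=\eta p/64$. Therefore

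$$\int c\ge\frac{\eta p}{64}\ge\int c_-,\qquad\text{and so}\qquad\int|c|\le3\int c .$$

Since $\ell X\Phi=-\int\psi'(s)U_{s\ell}(H-\mathbb EH)\,ds$, along the subsequence we get

$$\mathbb E\Phi^2\to\iint\psi(s)\psi(s')c(s-s')\,ds\,ds'=\Big(\int\psi^2+O(a)\Big)\int c,$$

$$\mathbb E(\ell X\Phi)^2\to\iint\psi'(s)\psi'(s')c(s-s')\,ds\,ds'=\Big(\int\psi'^2+O(a)\Big)\int c .$$

The implied constants depend only on $\psi$. So (13) holds when $\eta$ is small. ∎

## 6. Examples: proof of Theorem C

We use the following criterion on an ergodic component. If $S_T^2/T$ is uniformly integrable and $\mathbb ES_T^2/T$ converges, then (H) holds on that component. Indeed, every weak $L^1$ limit point of $S_T^2/T$ is invariant, hence constant.

### Anosov fields

A volume-preserving Anosov flow is ergodic. For smooth $f$, the variables $S_T/\sqrt T$ converge to $\mathcal N(0,\sigma^2)$ in law [Ra] and in all moments [MT]. By [Ra] and Livšic's theorem, $\sigma=0$ only if $f-\int f\,d\mu$ integrates to zero over every closed orbit. Part 1 now follows from the criterion and Theorem A.

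The fourth-moment bound and Kolmogorov's continuity criterion also give

$$\Big\|\max_{0\le t\le T}|S_t|\Big\|_{L^4}\le C\sqrt T . \tag{15}$$

### A periodic field in $\mathbb R^3$

We transplant a geodesic flow into $\mathbb T^3$ by slowing it down near a curve, in the spirit of Katok's slow-down construction [K].

**Construction.** Let $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ uniformize a torus with one cone point of order two. The closed manifold $M_0=\Gamma\backslash\mathrm{PSL}_2(\mathbb R)$ carries the Anosov geodesic field $b_0$ and its invariant volume $\mu_0$. The rotation subgroup acts on $M_0$ freely, except along one orbit $Z$.

Blow up $Z$, that is, replace it by its unit normal bundle. The result is a principal circle bundle over a torus with an open disc removed. This bundle is trivial. We identify it with

$$\Omega=(\mathbb T^2\setminus\text{open disc})\times\mathbb T\subset\mathbb T^3,$$

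where the circle acts by translation in $x_3$.

Define $\Psi:\Omega\to M_0$ as a composition of two maps. The first is an equivariant self-map of $\Omega$ that is a diffeomorphism of the interior and replaces the collar coordinate $\varrho$ by $e^{-1/\varrho}$ near $\partial\Omega$. The second is the blow-down map.

The blow-down sends $\partial\Omega$ to a curve. So it pulls any 2-form back to $d\varrho\wedge\alpha_1+\varrho\,\alpha_2$ with $\alpha_1,\alpha_2$ smooth. Hence the closed form $\Psi^*(\iota_{b_0}\mu_0)$ vanishes to infinite order on $\partial\Omega$. Extend it by zero and write it as $\iota_b\mu$, where $\mu$ is Lebesgue measure. Then $b$ is a $C^\infty$ divergence-free field on $\mathbb T^3$.

**The field is chaotic.** With a suitable orientation, $\Psi^*\mu_0=J\mu$ inside $\Omega$, where $J$ is positive and bounded. There $d\Psi\,b=Jb_0$. Thus $\Psi$ carries $\phi_t$ to the geodesic flow run for time

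$$\theta_t=\int_0^tU_sJ\,ds .$$

This time change is ergodic on $\Omega$, and $\theta_t/t$ converges almost everywhere to a constant $\bar J>0$. A time change preserves the linearized dynamics transverse to the orbits. Considering return times to a compact subset of the interior of $\Omega$, we get $\lambda\ge\bar J>0$ on $\Omega$.

**The field lines diffuse.** The form $\omega=\xi_1dx_1+\xi_2dx_2$ is exact near the removed solid torus. Subtracting an exact form does not change $K_\varepsilon$. So we may assume that $\omega$ vanishes near that solid torus. Then $\omega=\Psi^*\omega_0$ on $\Omega$, where $\omega_0$ is closed, is not exact, and has zero period on the rotation orbits.

The periods of $\omega_0$ define a nonzero homomorphism $\Gamma\to\mathbb R$. It vanishes on elements of finite order, so it is nonzero on some hyperbolic element. Hence $\omega_0$ has a nonzero period on some closed geodesic. Also $\int\omega_0(b_0)\,d\mu_0=0$, because $\iota_{b_0}\mu_0$ is exact. The Birkhoff integrals $S^0_t$ of $\omega_0(b_0)$ therefore have asymptotic variance $\sigma_0^2>0$. On $\Omega$,

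$$\int_0^Tf(\phi_tx)\,dt=S^0_{\theta_T(x)}(\Psi x),\qquad0\le\theta_T\le CT. \tag{16}$$

Estimate (15) for $S^0$ also holds, uniformly, for normalized length on each rotation orbit. To see this, move a uniformly distributed point of the orbit along the geodesic flow and then along the stable horocycle flow, for independent uniform times in $[0,1]$. By the Iwasawa decomposition, the resulting law has uniformly bounded density with respect to $\mu_0$. This move changes $S^0_t$ by $O(1)$, uniformly in $t\ge0$.

The measure $\Psi_*(\mu|_\Omega)$ is a mixture of such orbit measures. So the left side of (16) is $O(\sqrt T)$ in $L^4(\mu)$. Thus $\langle f\rangle=0$ and $S_T^2/T$ is uniformly integrable.

By (15) and $\theta_T/T\to\bar J$, replacing $\theta_T$ by $\bar JT$ in (16) causes an error $o(\sqrt T)$ in probability. By Eagleson's theorem [E], the central limit theorem for $S^0$ holds under every absolutely continuous initial law. Hence $S_T/\sqrt T$ converges in law on $\Omega$ to $\mathcal N(0,\bar J\sigma_0^2)$.

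Outside $\Omega$ we have $S_T=0$. The criterion above therefore gives (H) with $\sigma^2=\bar J\sigma_0^2\,1_\Omega$. Since $K_0=0$ and $\int\lambda\sigma^2d\mu>0$, Theorem A proves Part 2. ∎

## References

[AF] F. Arana-Herrera, G. Forni, *From limit theorems to mixing limit theorems*, arXiv:2405.16825.

[BK] R. P. Boas, M. Kac, *Inequalities for Fourier transforms of positive functions*, Duke Math. J. 12 (1945).

[Bo] M. Bostan, *Strongly anisotropic diffusion problems; asymptotic analysis*, J. Differential Equations 256 (2014); arXiv:1210.6330.

[BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.

[CC] B. Chandran, S. Cowley, *Thermal conduction in a tangled magnetic field*, Phys. Rev. Lett. 80 (1998).

[CHT] Y. Coudène, B. Hasselblatt, S. Troubetzkoy, *Multiple mixing from weak hyperbolicity by the Hopf argument*, Stoch. Dyn. 16 (2016).

[CIN] W. Cooperman, G. Iyer, J. Nolen, *Residual diffusivity for expanding Bernoulli maps*, arXiv:2505.19378.

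[DGG] T. Drivas, D. Ginsberg, H. Grayer II, *On the distribution of heat in fibered magnetic fields*, Comm. Math. Phys. 405 (2024), 57.

[E] G. K. Eagleson, *Some simple conditions for limit theorems to be mixing*, Theory Probab. Appl. 21 (1976).

[F] L. Fejér, *Über trigonometrische Polynome*, J. Reine Angew. Math. 146 (1916).

[HHP] P. Helander, S. Hudson, E. Paul, *On heat conduction in an irregular magnetic field. Part 1*, J. Plasma Phys. 88 (2022).

[K] A. Katok, *Bernoulli diffeomorphisms on surfaces*, Ann. of Math. 110 (1979).

[MT] I. Melbourne, A. Török, *Convergence of moments for Axiom A and non-uniformly hyperbolic flows*, Ergodic Theory Dynam. Systems 32 (2012).

[P] Ya. Pesin, *Characteristic Lyapunov exponents and smooth ergodic theory*, Russian Math. Surveys 32 (1977).

[PHH] E. Paul, S. Hudson, P. Helander, *Heat conduction in an irregular magnetic field. Part 2*, J. Plasma Phys. 88 (2022); arXiv:2108.06328.

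[PS] C. Pugh, M. Shub, *Ergodic attractors*, Trans. Amer. Math. Soc. 312 (1989).

[Ra] M. Ratner, *The central limit theorem for geodesic flows on n-dimensional manifolds of negative curvature*, Israel J. Math. 16 (1973).

[RR] A. B. Rechester, M. N. Rosenbluth, *Electron heat transport in a tokamak with destroyed magnetic surfaces*, Phys. Rev. Lett. 40 (1978).

[TZ] Z. Tao, M. Zworski, *Optimal enhanced dissipation for contact Anosov flows*, arXiv:2311.01000.
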